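\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ola}{\mathcal{O}^{\mathrm{la}}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\BdR}{\mathbb{B}_{\mathrm{dR}}^{+}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\cten}{\mathbin{\widehat{\otimes}}}
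\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Supercuspidal Hecke Eigenspaces]{The Composition Series of Supercuspidal Hecke Eigenspaces for $\GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any finite extension of $\Qp$. Completed cohomology attaches to a Hilbert modular form locally analytic representations of $\GL_2(F)$ and of its non-split inner form. We determine all of their subrepresentations when the form is supercuspidal at $p$. Both are multiplicity free of length $2^{[F:\Qp]}$, with constituents arranged as the vertices of a cube.
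\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $F$ is a finite extension of $\Qp$, $G=\GL_2(F)$, and $H$ is the unit group of the quaternion division algebra over $F$. The duality between the Lubin-Tate and Drinfeld towers relates $G$-equivariant objects on the Drinfeld upper half plane $\Omega$ to $H$-equivariant objects on the projective line. Kohlhaase \cite{KOH} studied this for vector bundles, and Taylor \cite{TAY} proved that the resulting Lubin-Tate bundles on $\Omega$ are exactly the bundles $\Psi_H(\xi)$ attached to finite-dimensional smooth representations $\xi$ of $H$.

Much of the interest of these bundles comes from the $p$-adic Langlands programme. When $F=\Qp$, the locally analytic representation of $G$ attached to a non-trianguline de Rham Galois representation of weights $0,1$ has two constituents: a smooth supercuspidal representation, and the dual of the sections of a Lubin-Tate bundle \cite{DLB}. When $F\neq\Qp$ such sections are analytic in only one embedding of $F$, and they account for a small part of the representation. In this paper we determine the structure of the whole representation.

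\subsection{Hecke Eigenspaces}\label{sect:setup}

Let $\mathbf F$ be a totally real field with $\mathbf F\otimes\Qp=F$. Let $\mathbf B$ be a totally definite quaternion algebra over $\mathbf F$ which is split at $p$, and let $\mathbf B'$ be obtained from $\mathbf B$ by changing the invariants at $p$ and at one infinite place. Fix a tame level $U^p$ and a large finite extension $E$ of $\Qp$ inside $K\coloneqq\mathbb C_p$. Write $\widehat S$ for the space of continuous $E$-valued functions on $\mathbf B^\times\backslash\widehat{\mathbf B}^\times/U^p$, and $\widetilde H^i$ for the completed cohomology of the Shimura curves of $\mathbf B'$. These are admissible Banach representations of $G$ and $H$ respectively.

Let $\bpi$ be an automorphic representation occurring in the locally algebraic vectors of $\widehat S$, with Galois representation $\rho$. We assume that \emph{$\bpi$ is supercuspidal at $p$ and that $\overline\rho$ is absolutely irreducible}. For a module $M$ over the Hecke algebra of level $U^p$, let $M[\bpi]$ be the space of Hecke-equivariant maps from $(\bpi^{p,\infty})^{U^p}$ to $M$. Then $\widetilde H^1[\bpi]$ is $\rho$-typic \cite[\S 5]{SCH}, and we set
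\[
\Pi\coloneqq\widehat S[\bpi]^{\mathrm{la}}\cten_E K,\qquad
\Xi\coloneqq\Hom_{\Gal_{\mathbf F}}(\rho,\widetilde H^1[\bpi])^{\mathrm{la}}\cten_E K,
\]
where $(-)^{\mathrm{la}}$ denotes the locally $\Qp$-analytic vectors. These are the global candidates for the locally analytic Langlands and Jacquet-Langlands correspondences.

Let $\Sigma$ be the set of embeddings $F\to K$. Over $K$, the Lie algebra of the derived group of either $G$ or $H$ is a sum $\bigoplus_{\sigma\in\Sigma}\fs_\sigma$ of copies of $\mathfrak{sl}_2$. For $J\subset\Sigma$, let $\Pi_J\subset\Pi$ consist of the vectors that generate a finite-dimensional $\fs_\sigma$-module for every $\sigma\notin J$. Define $\Xi_J$ in the same way, and put
\[
\pi_J\coloneqq\Pi_J\Big/\sum_{I\subsetneq J}\Pi_I,\qquad
\xi_J\coloneqq\Xi_J\Big/\sum_{I\subsetneq J}\Xi_I.
\]

\begin{theoremA}
The representations $\pi_J$, for $J\subset\Sigma$, are non-zero, topologically irreducible and pairwise non-isomorphic. Every closed subrepresentation of $\Pi$ is a sum of some of the $\Pi_J$. The same statements hold for $\Xi$.
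\end{theoremA}

Thus $\Pi$ and $\Xi$ have length exactly $2^{[F:\Qp]}$. The socle of $\Pi$ is its space of locally algebraic vectors, and the layers of its socle filtration are the sums $\bigoplus_{|J|=i}\pi_J$. There is no hypothesis on $p$, on the ramification of $F$, on the weight of $\bpi$, or on the restriction of $\overline\rho$ to a decomposition group at $p$.

That there should be $2^{[F:\Qp]}$ constituents, each occurring once, was predicted by Y.~Ding \cite{DINGY}. For $F=\Qp$ the structure of $\Pi$ is known from \cite{DLB,COL}, which use $(\varphi,\Gamma)$-modules; see also \cite{PAN2}. Still for $F=\Qp$, $\Xi$ is described geometrically in \cite{LSW}, and Xiao \cite{XIAO} proves irreducibility modulo finite-dimensional vectors when $\overline\rho$ is generic at $p$. For general $F$, Qiu and Su \cite{QS} describe the analogue of $\Pi_{\{\sigma\}}$ for unitary Shimura curves in terms of the Drinfeld tower, and Ardakov and Wadsley \cite{AW} prove irreducibility for line bundles coming from the first covering. Jiang \cite{JIA} finds a filtration of the expected shape on a complex of sheaves on Hilbert modular varieties, and P.~Ding \cite{DINGP} proves a general finite length theorem for $G$ and $H$. To our knowledge the length of $\Pi$ was not known for any $F\neq\Qp$.

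\subsection{Bundles of Infinite Rank}

The proof uses the two towers to pass back and forth between $\Pi$ and $\Xi$, removing one embedding at each step. Fix $\sigma\in\Sigma$, and let $\sN$ be a connected component of the infinite level Lubin-Tate space, base changed to $K$ along $\sigma$. A point $m$ of $\sN$ over a complete extension $L$ of $K$ has periods $x\in\Omega(L)$ and $y\in\bP^1(L)$. These determine Borel subalgebras $\fb_x$ and $\fb_y$ of the two algebras $\fs_\sigma$.

\begin{theoremB}
Suppose that $\bpi$ has trivial weight, that $\sigma\in J\subset\Sigma$, and that $m\in\sN(L)$ is not defined over $K$. Then there are isomorphisms, equivariant in $m$ under the two derived groups,
\[
(\pi_J\cten L)^{\fb_x}\cong\xi_{J\setminus\sigma}\cten L,\qquad
(\xi_J\cten L)^{\fb_y}\cong\pi_{J\setminus\sigma}\cten L.
\]
\end{theoremB}

In other weights this holds after applying a translation functor. For $J=\{\sigma\}$ the first isomorphism recovers the fibres of the Lubin-Tate bundle $\Psi_H(\xi_\emptyset)$. In all other cases the fibres have infinite rank.

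There are three ingredients. The first is a Cauchy transform, which identifies the highest weight vectors of $\Pi$ at $x$ with those of $\Xi$ at $y$. It is a version, at an arbitrary point, of Pan's calculation of the eigenvectors of a rational Borel subalgebra \cite{PAN1}. The second is Pan's description of the Fontaine operator \cite{PAN2}, extended in \cite{QS,JIA}, which tells us what it means for these vectors that $\rho$ is de Rham. With the connectedness of $\sN$, these two ingredients control every constituent which has a non-zero $\fb_x$-invariant vector. The third ingredient excludes all other constituents. It rests on the exactness of $\fb_x$-invariants at points not defined over $K$, a pointwise form of Beilinson-Bernstein localisation (cf.\ \cite{ARD}), and on an induction that uses a second embedding to study the first.

\begin{remark}
We do not prove that $\Pi$ depends only on the restriction of $\rho$ to $\Gal_F$, and we do not treat the trianguline case, in which the answer is different.
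\end{remark}

\subsection*{Outline of the Paper}
Section \ref{sect:generic} contains the general results on admissible representations that we need. Section \ref{sect:towers} recalls the locally analytic structure of the towers. We construct the Cauchy transform in Section \ref{sect:cauchy} and combine it with the de Rham property in Section \ref{sect:deRham} (Theorem \ref{thm:key}). Section \ref{sect:transfer} transfers subrepresentations between the two groups, and Section \ref{sect:proof} proves Theorems A and B.

\subsection*{Conventions}
We write $G^1$ and $H^1$ for the derived groups of $G$ and $H$. Unless stated otherwise, representations are admissible and locally analytic over $K$, and subrepresentations are closed. The theory of \cite{ST} is available over $K$ by \cite[\S 6]{ARD}. The letter $L$ denotes a complete extension of $K$ of countable type, so that the Hahn-Banach theorem applies to the spaces we dualise. For a Banach $K$-algebra $A$ we write $V_A=V\cten_KA$. A point of $\bP^1(L)$, or of the Berkovich line, is \emph{generic} if it is not a $K$-point.

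\section{Invariants at Generic Points}\label{sect:generic}

In this section $\GG$ is $G^1$ or $H^1$, and $\sigma\in\Sigma$ is fixed. Put $\fs=\fs_\sigma$, with Casimir element $c=h^2+2h+4fe$. For a point $x$ of the flag variety $\bP^1$ of $\fs$, let $\fn_x\subset\fb_x$ be the corresponding subalgebras. Throughout the section $V$ is a representation of $\GG$ with $cV=0$. On vectors killed by $\fn_x$ we then have $h(h+2)=0$, so the only possible weights are $0$ and $-2$.

\begin{defn}
For $x\in\bP^1(A)$ put $\Phi_x(V)\coloneqq V_A^{\fb_x}$. We call $V$ \emph{$\sigma$-torsion} if $\Phi_x(V)=0$ for all $L$ and all $x\in\bP^1(L)$.
\end{defn}

It is enough to test generic $x$. Indeed $\exp(\epsilon f)v$ converges for any given $v\in V$ and all small $\epsilon\in L$, and this moves an invariant vector from a $K$-point to a generic point.

\subsection{Exactness}

Write $V^*=\varprojlim_rN_r$ using the Fr\'echet-Stein structure. The functor $V\mapsto N_r$ is exact, and $V$ is the union of the $N_r^*$. Each $N_r$ is finitely generated over the completion $\widehat U_r$ of the enveloping algebra with respect to $p^r\mathfrak g_0$, where $\mathfrak g_0$ is a fixed lattice in $\Lie\GG$.

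Let $x$ be a generic Berkovich point. It has positive radius, so the vector fields $\mathfrak g_0$ are bounded on $\sH(x)$, and uniformly bounded on $\OO(U)$ for $U$ in a basis of affinoid neighbourhoods of $x$. Let $B$ be one of these algebras, and take $r\geq 1$ so large that $p^r\mathfrak g_0$ acts on all of them with norm at most $|p|$. Then $R\coloneqq B\cten\widehat U_r$ is a Banach algebra with $[X,b]=X(b)$, and it is noetherian. For $B=\OO(U)$ see \cite[\S 4.1]{ARD}. When $B$ is a field, the proof for Tate algebras by division with respect to leading terms applies unchanged, because commutators are smaller by a factor $|p|$. With the diagonal action,
\[
M\coloneqq B\cten N_r
\]
is a finitely generated $R$-module, so all its submodules are closed \cite[Prop.\ 2.1]{ST}.

Choose an $\mathfrak{sl}_2$-triple $(n,h,f)$ in $B\otimes\fs$ such that $\fn=Bn$ and $\fb=Bn+Bh$ are the tautological subalgebras, and let it act $B$-linearly on $M$.

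\begin{lemma}\label{lem:noeth}
The subspaces $\fn M$, $\fb M$ and $\ker(n^i)$ are $R$-submodules of $M$, and $h$ is $R$-linear on $M/\fn M$. Moreover $h$ kills $\ker(n)$.
\end{lemma}

\begin{proof}
The elements of $\fb$ define the zero vector field, so their $B$-linear action is their action as elements of $R$. They commute with $B$, and $[X,n],[X,h]\in Bn$ for $X\in\mathfrak g_0$. This gives the first sentence. Suppose that $v\in\ker(n)$ is non-zero of weight $-2$. Then $n^if^iv$ is a non-zero multiple of $v$ for every $i$, so the submodules $\ker(n^i)$ increase strictly. This is impossible as $M$ is noetherian.
\end{proof}

\begin{prop}\label{prop:exact}
For generic $x\in\bP^1(L)$, the functor $\Phi_x$ is exact on representations killed by $c$. In particular, sub-quotients of $\sigma$-torsion representations are $\sigma$-torsion.
\end{prop}

\begin{proof}
We may assume $L=B=\sH(x)$. Then $\Phi_x(V)$ is the direct limit over $r$ of the duals of the Banach spaces $M/\fb M$. The latter is the weight $0$ summand of $M/\fn M$, whose weights are $0$ and $2$. Given a short exact sequence, apply the snake lemma to $n$. The connecting map raises weights by $2$, so by Lemma \ref{lem:noeth} it lands in the weight $2$ summand. Hence $V\mapsto M/\fb M$ is exact.
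\end{proof}

\subsection{Existence of Highest Weight Vectors}

Let $\OO\cten V$ be the sheaf on the Berkovich line associated with $U\mapsto\varinjlim_r\Hom(N_r,\OO(U))$. By Tate acyclicity,
\begin{equation}\label{eqn:tate}
R\Gamma(\bP^1,\OO(i)\cten V)=R\Gamma(\bP^1,\OO(i))\otimes V.
\end{equation}

\begin{lemma}\label{lem:spread}
Let $\fq$ be $\fn$ or $\fb$, and let $x$ be a generic point with $V_{\sH(x)}^{\fq_x}=0$. For each large $r$, the Lie algebra complex $C^\bullet(\fq,\Hom(N_r,\OO(U)))$ is acyclic for all sufficiently small $U$ in our basis of neighbourhoods of $x$.
\end{lemma}

\begin{proof}
For $B=\sH(x)$ the subspace $\fq M$ is dense and closed, so it equals $M$. Let $v_1,\dots,v_s$ generate $N_r$, and write each as an element of $\fq M$. Approximating by finite sums with coefficients in $\OO(U)$ and then shrinking $U$, we obtain for $B=\OO(U)$ congruences $v_i\equiv\sum_ja_{ij}v_j$ modulo $\fq M$ with $a_{ij}\in R$ of norm less than $1$. Hence $M=\fq M$ over $U$.

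If $\fq=\fn$, then $n$ is surjective and the $\ker(n^i)$ stabilise, so $n$ is bijective. If $\fq=\fb$, then $h$ is surjective, hence bijective, on the noetherian module $M/\fn M$, and $h+2$ is bijective on $\ker(n)$. In both cases $C_\bullet(\fq,M)$ is acyclic. As a bounded complex of orthonormalisable $\OO(U)$-modules it is split, so its dual is acyclic.
\end{proof}

The next result is an analogue of Casselman's theorem for Harish-Chandra modules.

\begin{prop}\label{prop:casselman}
If $V\neq0$, then $V_L^{\fn_x}\neq0$ for some $L$ and some $x\in\bP^1(L)$.
\end{prop}

\begin{proof}
Suppose not. Then $n\colon\OO(-2)\cten V\to\OO\cten V$ is injective, and by Lemma \ref{lem:spread} it is bijective on generic stalks. We show that every constant section $v\in V$ lies in its image near each $K$-point. The local preimages then glue, and $v=0$ by \eqref{eqn:tate}.

Choose a coordinate $z$ at the point with $n=\exp(zf)\,e\exp(-zf)$. Fix $r$ with $v\in N_r^*$, and $\epsilon\notin|K^\times|$ so small that $\exp(zf)$ converges on $N_r^*$ for $|z|\leq2\epsilon$. By Lemma \ref{lem:spread} there are $r'\geq r$ and a thin annulus $U$ around $|z|=\epsilon$ such that $n$ has a bounded inverse on $\Hom(N_{r'},\OO(U))$. For $u\in N_r^*$ put
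\[
\psi_u=n^{-1}\exp(zf)u=\sum_{i\in\bZ}u_iz^i.
\]
As $\partial_z-f$ commutes with $n$, it kills $\psi_u$, so $fu_i=(i+1)u_{i+1}$. By assumption $f$ is injective on $V$, so $u_{-1}=0$ and inductively $u_i=0$ for all $i<0$. Therefore $n^{-1}v=\sum_jz^j\psi_{(-f)^jv/j!}$ extends over the disc.
\end{proof}

\subsection{Wall Crossing}

To handle the weight $-2$ we use a concrete form of the wall-crossing functors applied to completed cohomology in \cite{DINGY,SU,QS}. Let $d\colon V\to\fs^*\otimes V$ be the differential of the Lie algebra complex, and let $d^*\colon\fs^*\otimes V\cong\fs\otimes V\to V$ be the action map. Then $d^*d$ is a multiple of $c$, hence zero. Put
\[
V^\sigma\coloneqq V^{\fs},\qquad \overline V\coloneqq dV\cong V/V^\sigma,\qquad
TV\coloneqq Z^1(\fs,V)\cap\ker(d^*),\qquad Q(V)\coloneqq TV/\overline V.
\]

\begin{lemma}\label{lem:T}\leavevmode
\begin{enumerate}
\item We have $c\,TV=0$, $(TV)^{\fs}=0$ and $\fs\,Q(V)=0$.
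\item For $x\in\bP^1(A)$, evaluation at $f$ identifies $\Phi_x(TV)$ with the vectors of weight $-2$ in $V_A^{\fn_x}$. Moreover $\Phi_x(\overline V)=\Phi_x(V)/V^\sigma_A$.
\item If $Y$ is a sub-quotient of $V$, then $Y$, $TY$ and $H^1(\fs,Y)$ have finite filtrations by sub-quotients of $V^\sigma$ and $TV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a cocycle $\phi$ and $X\in\fs$ we have $X\cdot\phi=d(\phi(X))$. This gives the last two claims of (1), as $\fs$ is perfect, and shows that $d^*\phi\in V^\sigma$. It also shows that $\phi$ is $\fb_x$-invariant exactly when $\phi(e),\phi(h)\in V^\sigma_A$. In that case the cocycle relations read
\[
\phi(e)=0,\qquad e\phi(f)=\phi(h),\qquad h\phi(f)=-2\phi(f),
\]
and $d^*\phi$ is a non-zero multiple of $\phi(h)$. This proves the first claim of (2), and the second follows on taking $\phi=dv$.

A direct calculation using $cV=0$ shows that, on $\fs^*\otimes V$, the kernel of $c$ is $Z^1(\fs,V)$ and $c(c-8)$ is a multiple of $dd^*$. Let $\theta V$ be the generalised kernel of $c$ on $\fs^*\otimes V$, an exact functor of $V$. Then $c$ embeds $\theta V/Z^1(\fs,V)$ in $\overline V\subset TV$, and $d^*$ embeds $Z^1(\fs,V)/TV$ in $V^\sigma$. Now (3) follows because $Z^1(\fs,Y)\subset\theta Y$ is a sub-quotient of $\theta V$.
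\end{proof}

\subsection{Cuspidality}

Call a smooth representation of $G^1$ \emph{cuspidal} if its Jacquet module is zero, and a smooth representation of $H^1$ \emph{cuspidal} if an open subgroup acts trivially. Among smooth representations, both classes are closed under sub-quotients and extensions.

\begin{lemma}\label{lem:cusp}
Let $\sF$ be a $\GG$-equivariant sheaf of $K$-vector spaces on the Berkovich line whose generic stalks vanish. Then $\sF$ has no higher cohomology. If $\Gamma(\sF)$ is smooth and cuspidal, then it is zero.
\end{lemma}

\begin{proof}
Supports of sections consist of $K$-points, among which discs are open and closed. So a section can be restricted to a small disc and extended by zero, and $\sF$ is a filtered union of sheaves supported on profinite sets. This gives the first claim.

Let $u\in\Gamma(\sF)$ have $a$ in its support. If $\GG=H^1$, cutting $u$ down to small discs around $a$ shows that a subgroup acting trivially on $\Gamma(\sF)$ fixes $a$. But open subgroups are Zariski dense in $\SL_2$. If $\GG=G^1$, we may assume $a\neq\infty$. Choose $\epsilon$ such that $u$ is fixed by the translations $z\mapsto z+b$ with $b\in F$, $|b|\leq\epsilon$, and cut $u$ down to $|z-a|\leq\epsilon$. The result is fixed by the same translations, and its translates by the other cosets have disjoint supports. Its average over any compact group of translations is therefore non-zero, so it has non-zero image in the Jacquet module.
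\end{proof}

Let $\sC(V)$ be the complex of sheaves $C^\bullet(\fs,\OO\cten V)$, formed with the diagonal action. By \eqref{eqn:tate} its hypercohomology is $H^\bullet(\fs,V)$.

\begin{cor}\label{cor:torsion}
If $V$ is $\sigma$-torsion and $H^1(\fs,V)$ is smooth and cuspidal, then $V=0$.
\end{cor}

\begin{proof}
The complex $\sC(V)$ is an extension of $C^\bullet(\fb,\OO\cten V)$ by $\Omega^1\otimes C^{\bullet-1}(\fb,\OO\cten V)$, so its generic stalks are acyclic by Lemma \ref{lem:spread}. Lemma \ref{lem:cusp}, applied to its cohomology sheaves, gives $H^1(\fs,V)=0$. Hence $TV=\overline V$. By Lemma \ref{lem:T}(2), $V$ has no highest weight vectors at all, and Proposition \ref{prop:casselman} applies.
\end{proof}

\section{Locally Analytic Functions on the Two Towers}\label{sect:towers}

In this section we collect the geometric results that we use. Until Section \ref{sect:proof} we fix $\sigma\in\Sigma$ and regard $F$ as a subfield of $K$ through $\sigma$.

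\subsection{Notation}

By \cite{EME} and the Jacquet-Langlands correspondence, $\Pi_\emptyset$ and $\Xi_\emptyset$ are irreducible. They are the tensor products of an algebraic representation with, respectively, a supercuspidal representation of $G$ and a smooth representation of $H$ of dimension greater than $1$. On the derived groups the algebraic factor is $\Lambda=\bigotimes_\nu\Sym^{k_\nu}$. We put
\[
k=k_\sigma,\qquad k'=-k-2.
\]
The representation $\Pi$ has the infinitesimal character of $\Lambda$. This is the interpolation theorem of Dospinescu, Pa\v{s}k\=unas and Schraen \cite[Thm.\ 1.1, \S 9]{DPS}. It applies because the part of $\widehat S$ with fixed central character is injective over a small open subgroup of $G/F^\times$, the spherical Hecke algebra acts semisimply on locally algebraic vectors, and its localisation at $\overline\rho$ carries a Galois representation.

\subsection{The Infinite Level Space}

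Let $\sM$ be the infinite level Lubin-Tate space over $K$, which is also the infinite level Drinfeld space \cite{SW}. Its period maps
\[
\Omega\xleftarrow{\ x\ }\sM\xrightarrow{\ y\ }\bP
\]
are pro-\'etale torsors under $H$ and $G$ respectively, where $\bP$ is the projective line with its action of $H$. The space $\sM$ descends to $\breve E$, and we write $\Gal$ for the absolute Galois group of $\breve E$.

The crystalline comparison map for the universal formal module splits into $\Gal$-invariant matrices $P_\nu\in M_2(\BdR)$, for $\nu\in\Sigma$. The groups $G$ and $H$ act on $P_\nu$ through $\nu$, by left and right multiplication. For $\nu\neq\sigma$, $P_\nu$ is invertible. The determinant of $P_\sigma$ is $\delta=t\eta$ with $\eta$ a unit, and modulo $t$ its column and row lines are $x$ and $y$. So locally
\begin{equation}\label{eqn:coords}
P_\sigma=\begin{pmatrix}1&0\\x&1\end{pmatrix}
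\begin{pmatrix}a&0\\0&\delta/a\end{pmatrix}
\begin{pmatrix}1&y\\0&1\end{pmatrix},
\end{equation}
and we use the same letters for the reductions modulo $t$.

The $G$-locally analytic and $H$-locally analytic functions on $\sM$ form the same sheaf $\Ola$. It is killed by $\fn_x$ and $\fn_y$, and the two resulting Cartan actions agree \cite{DRC}. We normalise this action as $\sE=a\partial_a$, so that $c=\sE(\sE+2)$ on $\Ola$.

Over a small affinoid $U\subset\bP$, the torsor $y$ is induced from a torsor $U_\infty=\varprojlim U_n$ under a compact open subgroup of $G$. Let $z$ be the tuple formed by $x$, $a$, $\eta$ and the entries of the $P_\nu$ with $\nu\neq\sigma$. By \cite[Thm.\ 4.3.9]{PAN1} and its extension to general $F$ \cite[\S 3]{QS}, after reindexing there are approximations $z_n\in\OO(U_n)$ to $z$ with
\begin{equation}\label{eqn:series}
\Ola(U_\infty)=\varinjlim_n\OO(U_n)\langle p^{-n}(z-z_n)\rangle,
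\end{equation}
compatibly with shrinking $U$. In particular, for $\nu\neq\sigma$ the two algebras $\fs_\nu$ span the same $\Ola$-module of derivations, being related by conjugation by $P_\nu$.

Let $\sN$ be a fibre of the determinant map on $\sM$. It is an $H^1$-torsor over $\Omega$ and a $G^1$-torsor over $\bP$, and its stabiliser in $G\times H$ surjects onto each factor. Its finite level quotients over $\Omega$ are geometrically connected \cite{STR,KOH}. So is $\sN$: as $H^1$ has open Frattini subgroup, the preimage of a large connected affinoid of $\Omega$ is connected at every level.

\begin{lemma}\label{lem:identity}
Suppose that a set of locally analytic functions on $\sN_L$ generates an ideal stable under $\Lie G^1$ and $\Lie H^1$. If these functions have a common zero, then they are all zero. In particular, a locally analytic function killed by both Lie algebras is constant.
\end{lemma}

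\begin{proof}
On $\sN$ the determinants $\eta$ and $\det P_\nu$ are constant. Imposing this in \eqref{eqn:series} gives smooth affinoids whose tangent sheaves are generated by the two Lie algebras. So the locus in $\sN_L$ where a function vanishes with all its derivatives is open and closed.
\end{proof}

\subsection{The Shimura Curve}

By the theorem of \v{C}erednik and Drinfeld \cite[Thm.\ 6.1]{SCH}, the Shimura curve of $\mathbf B'$ with infinite level at $p$ is
\[
X=\big(\mathbf B^\times\backslash\widehat{\mathbf B}^\times/U^p\big)\times^G\sM,
\]
compatibly with $H$, $\Gal$ and the Hecke operators. Thus $y$ descends to $X$. Let $\zeta$ be the central character of $\Xi$, and let $\sG$ be the $\zeta$-eigenspace in $y_*\Ola_X$. The central derivation that scales $P_\sigma$ is $\sE+2\eta\partial_\eta$. It acts on $\sG$ by an integer of the same parity as $k$, say $k+2j$. For $\lambda,\mu\in\bZ$ put
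\[
\sG_{\lambda,\mu}\coloneqq\ker(\sE-\mu\mid\sG)\otimes\OO_{\bP}(\lambda-\mu).
\]

\begin{prop}\label{prop:G}\leavevmode
\begin{enumerate}
\item The map $\sE-\mu$ is surjective on $\sG$, and $\sG$ and the $\sG_{\lambda,\mu}$ are acyclic on small affinoids.
\item Let $m\in\sM(A)$, with $A$ perfectoid. Restriction to the $G$-orbit of $m$ identifies the fibre of $\sG_{\mu,\mu}\cten A$ at $y(m)$ with the vectors of weight $\mu$ and central character $\zeta$ in $(\widehat S^{\mathrm{la}}\cten A)^{\fn_{x(m)}}$.
\item $H^i(\bP,\sG)$ is the $\zeta$-eigenspace of $\widetilde H^{i,\mathrm{la}}\cten K$, and its Sen operator is $\frac12(\sE-k)-j$.
\end{enumerate}
\end{prop}

\begin{proof}
For small $U$, $\sG(U)$ is a direct summand of a finite sum of copies of the $\zeta$-eigenspace of \eqref{eqn:series}. So (1) follows from Tate acyclicity and termwise integration in $\log a$. The fibre of \eqref{eqn:series} at $y(m)$ consists of the functions of $g\in G$ that are locally power series in $z(gm)$. The map $g\mapsto z(gm)$ extends to the quotient map of the algebraic group by the unipotent subgroup with Lie algebra $\fn_{x(m)}$, which gives (2).

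Part (3) is \cite[Thm.\ 6.2.6, Thm.\ 7.2.1]{RC}. Passing to $\zeta$-eigenspaces is exact, as the image of the centre in $\mathrm{Aut}(X)$ acts on $\pi_0(X)$ with finite stabilisers. In our normalisation the Sen operator is $-\eta\partial_\eta$, because $\Gal$ fixes the $P_\nu$ and acts on $\eta$ by the inverse of the cyclotomic character.
\end{proof}

At a good place $v$, the central Hecke operator $T_v^2-(1+q_v)^2S_v$ kills $\widetilde H^0$ and is non-zero on $\bpi$. Call a Hecke module \emph{negligible} if a power of this operator kills it. A map with negligible kernel and cokernel becomes an isomorphism after applying $(-)[\bpi]$.

\begin{cor}\label{cor:HT}
For $\mu\in\{k,k'\}$ we have $H^1(\bP,\sG_{\mu,\mu})[\bpi]\cong\Xi$.
\end{cor}

\begin{proof}
The left side is the $\mu$-eigenspace of $\sE$ on $H^1(\bP,\sG)[\bpi]=\rho\otimes\Xi$. The representation $\rho$ occurs in classical cohomology, so it is de Rham with distinct $\sigma$-weights. Hence $\sE$ acts through the first factor with two distinct eigenvalues. These are $k$ and $k'$, because $\sE(\sE+2)=k(k+2)$ on $\rho\otimes\Xi_\emptyset$.
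\end{proof}

\section{The Cauchy Transform}\label{sect:cauchy}

In this section we compare highest weight vectors in $\Pi$ and $\Xi$. From now on $A$ is either a perfectoid field $L$ or the ring of functions on a small affinoid perfectoid open subset of $\sN$, and $m\in\sN(A)$ has periods $x$ and $y$. For an $A$-module $M$ with an action of $\fs_\sigma$, put $\Phi^\lambda_x(M)=\Hom_{\fb_x}(\ell_x^{\otimes\lambda},M)$, where $\ell_x$ is the $\fb_x$-stable line in the standard representation. After choosing a basis of $\ell_x$, this is the space of highest weight vectors of weight $\lambda$. Set
\[
M_{\lambda,\mu}\coloneqq H^1(\bP,\sG_{\lambda,\mu}\cten A)[\bpi],
\]
computed using a finite covering by small affinoids, one of which contains $y$. As $-\cten A$ preserves strict exact sequences, $M_{k,k}\cong\Xi_A\cong M_{k',k'}$.

Since the tautological nilpotent subalgebra kills $\sG$, the sum $\bigoplus_\lambda\sG_{\lambda,\mu}$ is a graded module over the differential operators on $\mathbb A^2\setminus0$. Concretely, writing $P_\sigma$ modulo $t$ as the product of a column $u$ and a row $w$, the sections of $\sG_{\lambda,\mu}$ are functions homogeneous of degree $\lambda$ in $w$ and $\mu$ in $u$. Choose unimodular coordinates $w_1,w_2$ over $A$ with $w_1(y)=0$. Then on $\sG_{\lambda,\mu}\cten A$ we have
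\begin{equation}\label{eqn:weyl}
e=w_1\partial_2,\qquad h=w_1\partial_1-w_2\partial_2,\qquad f=w_2\partial_1,\qquad w_1\partial_1+w_2\partial_2=\lambda,
\end{equation}
where $e$ and $h$ span $\fb_y$.

Multiplication by $w_1$ from $\sG_{\lambda,\mu}\cten A$ to $\sG_{\lambda+1,\mu}\cten A$ is injective. Its cokernel is the fibre at $y$, where we trivialise $\OO(1)$ by $w_2$. By Proposition \ref{prop:G}(2), the connecting homomorphism gives a map
\[
C_{\lambda,\mu}\colon\Phi^\mu_x(\Pi_A)\to M_{\lambda,\mu},
\]
which sends $\phi$ to the class of a simple pole at $y$ with residue $\phi$.

\begin{prop}\label{prop:cauchy}
Let $\lambda,\mu\in\{k,k'\}$ with $\lambda\leq\mu$. Then $C_{\lambda,\mu}$ is an isomorphism onto $\Phi_y^{-\lambda-2}(M_{\lambda,\mu})$.
\end{prop}

\begin{proof}
We omit $A$ from the notation for sheaves. By \eqref{eqn:weyl}, a class $u\in H^i(\sG_{\lambda+1,\mu})$ with $\partial_1u=\partial_2u=0$ is killed by $\lambda+1\neq0$, so is zero. Multiplication by $w_2^{\mu-\lambda}$ embeds $H^0(\sG_{\lambda,\mu})$ in $H^0(\sG)$, so it is negligible. Hence so is $H^0(\sG_{\lambda+1,\mu})$, and $C_{\lambda,\mu}$ is an isomorphism onto the kernel of $w_1$ on $M_{\lambda,\mu}$. For $v\in M_{\lambda,\mu}$ we have
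\[
\partial_2(w_1v)=ev,\qquad \partial_1(w_1v)=\tfrac12(h+\lambda+2)v.
\]
So $w_1v=0$ if and only if $v$ is a highest weight vector of weight $-\lambda-2$.
\end{proof}

As the tangent space of $\bP$ at $y$ is $\ell_y^{\otimes-2}$, this isomorphism does not depend on the coordinates. It is therefore natural in $(A,m)$ and equivariant for $G^1\times H^1$, and it is equivariant up to scalars for the whole stabiliser of $\sN$. For $\nu\neq\sigma$ both algebras $\fs_\nu$ act $\OO_{\bP}$-linearly, so $C_{\lambda,\mu}$ intertwines their actions through conjugation by $P_\nu(m)$. For $\lambda=\mu$ it is a topological isomorphism by the open mapping theorem.

\section{The de Rham Condition}\label{sect:deRham}

In this section we use that $\rho$ is de Rham. There are two commuting Bol operators
\[
D_y=w_2^{-k-1}\partial_1^{k+1}\colon\sG_{k,\mu}\to\sG_{k',\mu},\qquad
D_x=(\eta a^{-2})^{k+1}\partial_x^{k+1}\colon\sG_{\lambda,k}\to\sG_{\lambda,k'}.
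\]
They are independent of the unimodular coordinates and commute with $H^1$ and the Hecke operators. In the coordinates \eqref{eqn:coords}, $D_y=\pm\partial_y^{k+1}$. The operator $D_x$ is $\OO_{\bP}$-linear, and on fibres it is $f^{k+1}\colon\Phi_x^k\to\Phi_x^{k'}$, up to a unit which we suppress.

Pan discovered that $D_yD_x$ is the Fontaine operator \cite{PAN2}; see \cite{QS,JIA} for general $F$. We give a direct proof of the consequence that we need.

\begin{prop}\label{prop:fontaine}
The map $D_yD_x\colon M_{k,k}\to M_{k',k'}$ is zero.
\end{prop}

\begin{proof}
By continuity we may take $A=K$. Let $\sA_i=(t^{j+i}\sG)^{\Gal}$, a sheaf on $\bP_{\breve E}$. The coordinates other than $\eta$ are $\Gal$-invariant, so their approximations in \eqref{eqn:series} can be taken over $\breve E$. Hence the sections of $\sA_i$ are locally of the form $\delta^{j+i}\phi$, where $\phi$ is a power series over $\breve E$ that does not involve $\eta$ and has $\sE\phi=(k-2i)\phi$. Moreover $\sA_i\cten_{\breve E}K=t^{j+i}\sG_{k-2i,k-2i}$. It therefore suffices to show that $D_yD_x$ kills each $v\in H^1(\sA_0)[\bpi]$.

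Let $\sB$ be the sheaf of $\Gal$-invariant, $H$-locally analytic sections of $y_*(t^j\BdR/t^{j+k+2}\BdR)$ with central character $\zeta$. A power series $\phi$ as above has a lift $s(\phi)$ to $\BdR/t^{k+2}$, obtained by substituting the coordinates \eqref{eqn:coords} and the entries of the $P_\nu$ for their reductions. This makes sense because $U_n$ is \'etale over the $y$-line and $t$ is nilpotent. By Taylor's formula $s(\phi)$ is locally analytic, and $\Lie H$ acts on it by the chain rule. Thus the $t$-adic filtration of $\sB$ has graded pieces $\sA_0,\dots,\sA_{k+1}$.

Differentiating \eqref{eqn:coords}, we find that the standard basis of $\fs_\sigma\subset K\otimes\Lie H$ acts by
\[
\partial_y,\qquad a\partial_a-2y\partial_y,\qquad ya\partial_a-y^2\partial_y+\delta a^{-2}\partial_x.
\]
Therefore
\[
c=a\partial_a(a\partial_a+2)+\Delta,\qquad \Delta=4\delta a^{-2}\partial_x\partial_y.
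\]
On $\delta^{j+i}s(\phi)$ the first term is the scalar $c_i=(k-2i)(k-2i+2)$, while $\Delta$ increases $i$ by one. As $c_0=c_{k+1}$, we have
\[
q(c)\coloneqq\prod_{i=0}^{k}(c-c_i)=\prod_{i=1}^{k+1}(c-c_i).
\]
By the second expression, $q(c)$ kills the kernel of $\sB\to\sA_0$. By the first, the resulting map $\sA_0\to\sA_{k+1}\subset\sB$ is $\Delta^{k+1}=\pm(4t)^{k+1}D_yD_x$.

Since $\bP$ is a curve, $v$ lifts to $H^1(\sB)$. Let $\tilde v$ be the image of a lift in
\[
H^1_{\text{pro\'et}}(X,t^j\BdR/t^{j+k+2}\BdR)=\widetilde H^1\cten_E\,t^jB_{\mathrm{dR}}^+/t^{j+k+2}B_{\mathrm{dR}}^+,
\]
the equality being the primitive comparison theorem. Then $q(c)\tilde v=\pm(4t)^{k+1}D_yD_xv$. As $\rho$ is de Rham, $v$ has another $\Gal$-invariant locally analytic lift $\tilde v'$ that lies in the $\bpi$-eigenspace, where $c=c_0$. The difference $\tilde v-\tilde v'$ is $\Gal$-invariant, locally analytic and divisible by $t^{j+1}$. By Proposition \ref{prop:G}(3), $c-c_i$ kills the $\Gal$-invariants of $t^{j+i}H^1(\sG)$. So the second expression for $q(c)$ kills $\tilde v-\tilde v'$, and $q(c)\tilde v=0$.
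\end{proof}

We now reduce to the trivial weight. The translation functor, which takes the summand of $V\otimes\Lambda^*$ with trivial infinitesimal character, is an equivalence between the admissible representations with these two infinitesimal characters \cite{JLS}. It turns $\fs_\nu$-finite vectors into $\fs_\nu$-invariant vectors. It takes the Verma modules of weights $k$ and $k'$ to those of weights $0$ and $-2$, so it turns $f^{k+1}\colon\Phi^k_x\to\Phi^{k'}_x$ into $f\colon\Phi^0_x\to\Phi_x^{-2}$. By Lemma \ref{lem:T}(2), this last map is $d\colon\Phi_x(V)\to\Phi_x(TV)$.

\emph{From now on $\Pi$ and $\Xi$ denote the translated representations.} Thus $\Pi_J$ is the subspace killed by $\fs_\nu$ for all $\nu\notin J$, and similarly for $\Xi_J$.

\begin{thm}\label{thm:key}
For $m\in\sN(A)$ there are topological isomorphisms
\[
\iota_m\colon\Phi_y(\Xi)\xrightarrow{\sim}\Phi_x(T\Pi),\qquad
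\iota'_m\colon\Phi_x(\Pi)\xrightarrow{\sim}\Phi_y(T\Xi),
\]
with the naturality and equivariance properties listed at the end of Section \ref{sect:cauchy}, such that
\begin{equation}\label{eqn:inclusions}
\Phi_x(\overline\Pi)\subset\iota_m(\Xi^\sigma_A),\qquad
\Phi_y(\overline\Xi)\subset\iota'_m(\Pi^\sigma_A).
\end{equation}
\end{thm}

\begin{proof}
We take for $\iota_m$ and $\iota'_m$ the translates of $C_{k',k'}^{-1}$ and $C_{k,k}$, using $\Sym^{k_\nu}P_\nu(m)$ to identify the algebraic factors at $\nu\neq\sigma$. We check \eqref{eqn:inclusions} before translation. Note that $C_{k,\mu}=w_2^{2k+2}C_{k',\mu}$, that $D_xC_{\lambda,k}=C_{\lambda,k'}f^{k+1}$, and that $f^{k+1}$ is the composite of $D_y$ and $w_2^{2k+2}$ in either order.

Let $\phi\in\Phi^k_x(\Pi_A)$. By Proposition \ref{prop:fontaine},
\[
0=D_yD_xC_{k,k}\phi=D_yw_2^{2k+2}C_{k',k'}f^{k+1}\phi=f^{k+1}C_{k',k'}(f^{k+1}\phi).
\]
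So the highest weight vector $C_{k',k'}(f^{k+1}\phi)$ is $\fs_\sigma$-finite, which is the first inclusion.

Let $v\in\Phi^k_y(M_{k,k})$. Then $D_yv\in\Phi^k_y(M_{k',k})$, so $D_yv=C_{k',k}\phi$ for some $\phi\in\Phi_x^k(\Pi_A)$ by Proposition \ref{prop:cauchy}. Hence $f^{k+1}v=C_{k,k}\phi$. Also $0=D_xD_yv=C_{k',k'}f^{k+1}\phi$, so $\phi$ is $\fs_\sigma$-finite. This is the second inclusion.
\end{proof}

\section{Transfer of Subrepresentations}\label{sect:transfer}

Theorem \ref{thm:key} is symmetric in the two groups, and we now treat them together. Let $\sigma\in J\subset\Sigma$, and let $(V,W)$ be $(\Pi_J,\Xi_J)$ or $(\Xi_J,\Pi_J)$. Write $\GG$ and $\HH$ for the derived groups acting on $V$ and $W$, and rename the period maps so that $x$ belongs to $\GG$ and $y$ to $\HH$. Taking $\fs_\nu$-invariants for $\nu\notin J$ gives isomorphisms
\[
\iota_m\colon\Phi_y(W)\to\Phi_x(TV),\qquad \iota'_m\colon\Phi_x(V)\to\Phi_y(TW)
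\]
satisfying \eqref{eqn:inclusions}. Call $m\in\sN(L)$ \emph{generic} if $x(m)$ is. After enlarging $L$, every generic point of $\bP^1(L)$ is of the form $x(m)$.

For $w\in W^\sigma_L$ and a continuous functional $\ell$ on $(TV)_L$, the tautological points give a function $\langle\ell,\iota w\rangle$ on $\sN_L$. It depends continuously and $\HH$-equivariantly on $w$, so it is locally analytic. The Lie algebra of $\HH$ acts on it through $w$, and that of $\GG$ through $\ell$.

\begin{prop}\label{prop:first}
For each $\GG$-subrepresentation $Y\subset TV$ there is an $\HH$-subrepresentation $W(Y)\subset W^\sigma$ such that, for every $L$ and every $m\in\sN(L)$,
\[
W(Y)_L=\{w\in W^\sigma_L\mid\iota_m(w)\in Y_L\}.
\]
If $Y$ is stable under the full group $G$ or $H$ acting on $V$, then $W(Y)$ is stable under the full group acting on $W$.
\end{prop}

\begin{proof}
Fix $w$, and consider the ideal generated by the $\langle\ell,\iota w\rangle$ with $\ell$ vanishing on $Y_L$. It is stable under $\Lie\GG$, hence under the factors $\fs_\nu$ of $\Lie\HH$ with $\nu\neq\sigma$. The remaining factor $\fs_\sigma$ kills its generators. By Lemma \ref{lem:identity}, whether $\iota_m(w)\in Y_L$ does not depend on $m$. Define $W(Y)$ using a $K$-point. The claims about stability follow from equivariance, as the stabiliser of $\sN$ surjects onto $G$ and $H$.
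\end{proof}

\begin{prop}\label{prop:second}
There is a $\GG$-subrepresentation $Y_0$ with $\overline V\subset Y_0\subset TV$ and the following properties.
\begin{enumerate}
\item $W(Y_0)=W^\sigma$, and for $\GG$-subrepresentations $Y_1\subset Y_2\subset Y_0$ and generic $m$, $\iota_m$ induces an isomorphism
\[
(W(Y_2)/W(Y_1))_L\xrightarrow{\sim}\Phi_x(Y_2/Y_1).
\]
\item $TV/Y_0$ is isomorphic to a $\GG$-subrepresentation of $V^\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $Q=Q(V)$. Fix a functional $\ell$ on $Q_L$, and consider the ideal generated by the $\langle\ell,\iota w\rangle$ for $w\in W^\sigma$. It is stable under $\Lie\HH$, hence under the factors $\fs_\nu$ of $\Lie\GG$ with $\nu\neq\sigma$, and $\fs_\sigma$ kills $Q$. By Lemma \ref{lem:identity} and Hahn-Banach, the closure of the image of $\iota_m(W^\sigma_L)$ in $Q_L$ does not depend on $m$. It is therefore $Q_{0,L}$ for a $\GG$-subrepresentation $Q_0\subset Q$. Let $Y_0$ be the preimage of $Q_0$, so that $W(Y_0)=W^\sigma$.

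Let $m$ be generic. By Proposition \ref{prop:exact} the map $\Phi_x(TV)\to Q_L$ is surjective, hence open. By \eqref{eqn:inclusions} its kernel $\Phi_x(\overline V)$ lies in the closed subspace $\iota_m(W^\sigma_L)$. The image of this subspace is therefore closed, and
\[
\Phi_x(Y_0)=\iota_m(W^\sigma_L).
\]
Hence $\Phi_x(Y)=\iota_m(W(Y)_L)$ for all $Y\subset Y_0$, and (1) follows from Proposition \ref{prop:exact}.

For (2), apply Proposition \ref{prop:first} to the pair $(W,V)$ and to $\overline W\subset TW$. With \eqref{eqn:inclusions}, this gives $V'\subset V^\sigma$ such that $\iota'_m(V'_A)=\Phi_y(\overline W)$; here we use that membership of $\overline W_A$ or $V'_A$ can be tested at points. Consider the composite
\[
\kappa_m\colon V'_A\xrightarrow{\ \iota'_m\ }\Phi_y(\overline W)=\Phi_y(W)/W^\sigma_A\xrightarrow{\ \iota_m\ }(TV/Y_0)_A,
\]
which is bijective for generic $m$. Its matrix coefficients are $\HH$-invariant functions of $m$. They are therefore killed by $\Lie\HH$ and by the factors $\fs_\nu$ of $\Lie\GG$ with $\nu\neq\sigma$. They are killed by $\fs_\sigma$ because both $V'$ and $TV/Y_0$ are. So $\kappa_m$ is constant by Lemma \ref{lem:identity}. It is thus a $\GG$-equivariant map $V'\to TV/Y_0$ defined over $K$, and it is bijective since it becomes so over some $L$.
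\end{proof}

\section{The Composition Series}\label{sect:proof}

In this section we first exclude torsion sub-quotients, and then count constituents. The restrictions of $\Pi_\emptyset$ and $\Xi_\emptyset$ to the derived groups are smooth, cuspidal and semisimple, and do not contain the trivial representation.

\begin{prop}\label{prop:base}
Let $V$ be $\Pi_{\{\sigma\}}$ or $\Xi_{\{\sigma\}}$. Then $V$ has no non-zero $\sigma$-torsion $\GG$-sub-quotient, and $V^\sigma$ is not a direct summand of $V$.
\end{prop}

\begin{proof}
We use Section \ref{sect:transfer} with $J=\{\sigma\}$, so that representations killed by $\fs=\fs_\sigma$ are smooth. Let $Y_2/Y_1$ be a smooth sub-quotient of $Y_0$. The map $W(Y_2)_A\to(Y_2/Y_1)_A$ induced by $\iota_m$ is constant in $m$ by Lemma \ref{lem:identity}. So it factors through the $\HH$-coinvariants of $W(Y_2)$, which vanish. As it is surjective for generic $m$, $Y_2=Y_1$. In particular $Y_0=\overline V$, and every smooth sub-quotient of $TV$ is cuspidal by Proposition \ref{prop:second}(2). By Lemma \ref{lem:T}(3), $H^1(\fs,Y)$ is cuspidal for every sub-quotient $Y$ of $V$. The first claim now follows from Corollary \ref{cor:torsion}.

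All of this also holds with $V$ and $W$ exchanged. As $Y_0=\overline V$, both inclusions \eqref{eqn:inclusions} are equalities. Suppose that $V=V^\sigma\oplus Y$. Then $\Phi_x(Y)\cong\Phi_x(\overline V)\cong W^\sigma_A$ and
\[
\Phi_y(TW)=\Phi_y(\overline W)\oplus\iota'_m\Phi_x(Y).
\]
A non-zero $w\in W^\sigma$ thus gives a $\GG$-invariant section of $\OO_{\sN}\cten TW$ killed by $\Lie\HH$. It descends to an $\fs$-invariant section of $\OO\cten TW$ on the period domain $y(\sN)$. Its image in $\OO\cten Q(W)$ is nowhere zero and $\fs$-invariant, so it is a non-zero constant $q\in Q(W)$. As $(TW)^\fs=0$, the boundary of $q$ is a non-zero class in
\[
H^1(\fs,\overline W)=\mathbb H^1(\bP^1,\sC(\overline W)),
\]
and we have just shown that it restricts to zero on $y(\sN)$. Hence $\mathbb H^1_Z(\sC(\overline W))\neq0$, where the complement $Z$ of $y(\sN)$ is either $\bP^1(F)$ or empty.

On the other hand $\mathbb H^0(y(\sN),\sC(\overline W))=0$. Indeed, an $\fs$-invariant section of $\OO\cten\overline W$ takes values in $\Phi_y(\overline W)$, so it corresponds under $\iota'$ to a $\GG$-equivariant function $\sN\to V^\sigma$ killed by $\Lie\HH$. Such a function is constant by Lemma \ref{lem:identity}, hence zero. Therefore $\mathbb H^1_Z(\sC(\overline W))$ embeds in the cuspidal representation $H^1(\fs,\overline W)$. As $Z$ is profinite, it is the space of sections of an equivariant sheaf supported on $Z$. It vanishes by Lemma \ref{lem:cusp}, a contradiction.
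\end{proof}

We now let the embedding vary, and write $T_\nu$ for the functor $T$ attached to $\nu\in\Sigma$.

\begin{prop}\label{prop:notorsion}
For all $J\subset\Sigma$ and $\sigma\in\Sigma$, neither $\Pi_J$ nor $\Xi_J$ has a non-zero $\sigma$-torsion sub-quotient as a representation of the derived group.
\end{prop}

\begin{proof}
We use induction on $|J|$. The claim is clear if $\sigma\notin J$, and it is Proposition \ref{prop:base} if $J=\{\sigma\}$. Otherwise choose $\nu\in J\setminus\sigma$, and apply Section \ref{sect:transfer} to the embedding $\nu$. The induction hypothesis applies to $V^\nu$ and $W^\nu$.

Suppose that $Y\neq0$ is a $\sigma$-torsion sub-quotient of $V$. Then $T_\nu Y\subset\fs_\nu^*\otimes Y$ is also $\sigma$-torsion. By Proposition \ref{prop:casselman} and Lemma \ref{lem:T}(2), at least one of $Y$ and $T_\nu Y$ is not $\nu$-torsion. By Lemma \ref{lem:T}(3) and Proposition \ref{prop:second}(2), it is filtered by sub-quotients of $V^\nu$ and $Y_0$. Some graded piece $Y'$ is not $\nu$-torsion, and $Y'$ is $\sigma$-torsion by Proposition \ref{prop:exact}.

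By induction $Y'$ is not a sub-quotient of $V^\nu$, so it is one of $Y_0$. By Proposition \ref{prop:second}(1), for some generic $m$ the space $Y'_L$ contains $W'_L$, where $W'$ is a non-zero sub-quotient of $W^\nu$. This inclusion respects the actions of $\fs_\sigma$ up to conjugation by $P_\sigma(m)$. By induction, after enlarging $L$, $W'_L$ has a non-zero vector killed by a Borel subalgebra of $\fs_\sigma$. So $Y'$ is not $\sigma$-torsion, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
From here on, subrepresentations and lengths refer to the full groups $G$ and $H$. Let $(V,W)$ be $(\Pi,\Xi)$ or $(\Xi,\Pi)$, and let $\sigma\in J$. By Proposition \ref{prop:second}(1) and Proposition \ref{prop:notorsion}, the map $Y\mapsto W(Y)$ from subrepresentations of $V_J/V_{J\setminus\sigma}$ to subrepresentations of $W_{J\setminus\sigma}$ is strictly increasing. Hence
\[
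\length(V_J)\leq\length(V_{J\setminus\sigma})+\length(W_{J\setminus\sigma}),
\]
and by induction $\length(V_J)\leq2^{|J|}$.

Define the \emph{type} of a constituent to be the set of $\nu$ such that $\fs_\nu$ acts non-trivially on it. Let $\fa_J=\prod_{\nu\in J}\fs_\nu U(\fs_\nu)$, so that $\fa_J^2=\fa_J$. We claim that $\fa_JV_J\neq0$. For $\sigma\in J$ and a $K$-point $m$, $\iota_m$ embeds $W_{J\setminus\sigma}$ in the vectors of $V_J$ on which an element $h\in\fs_\sigma$ acts by $-2$, compatibly with $\fa_{J\setminus\sigma}$. By induction $h\,\fa_{J\setminus\sigma}V_J\neq0$, as claimed. As $\fa_J$ is idempotent, it acts non-trivially on some constituent of $V_J$, which must have type $J$. So $V_J$ has constituents of all $2^{|J|}$ types $I\subset J$, and by the upper bound there is exactly one of each type. The subrepresentation $\sum_{I\subsetneq J}V_I$ accounts for precisely those with $I\neq J$. Therefore $\pi_J$ and $\xi_J$ are irreducible of type $J$.

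Both $V/V^\sigma$ and $W^\sigma$ have length $2^{|\Sigma|-1}$, so $Y\mapsto W(Y)$ takes any composition series of the first to a composition series of the second. By Proposition \ref{prop:second}(1), it takes the constituent of type $J$ to one of type $J'\subset J\setminus\sigma$. As $J\mapsto J'$ is a bijection onto the subsets of $\Sigma\setminus\sigma$, we have $J'=J\setminus\sigma$. This proves Theorem B.

Finally, $V$ is multiplicity free, so a subrepresentation $Y$ is determined by the types occurring in it. It remains to show that if $J$ occurs in $Y$ and $\sigma\in J$, then so does $J\setminus\sigma$. We prove this for $\Pi$ and $\Xi$ together by induction on $|J|$. If $J=\{\sigma\}$ and $\emptyset$ does not occur, then $Y\cap V_{\{\sigma\}}$ is a complement to $V_\emptyset$, contrary to Proposition \ref{prop:base}. Otherwise choose $\nu\in J\setminus\sigma$, and apply the previous paragraph, for the embedding $\nu$, to the image of $Y$ in $V/V^\nu$. We obtain a subrepresentation of $W^\nu$ whose types are the sets $I\setminus\nu$, where $I$ occurs in $Y$ and contains $\nu$. The type $J\setminus\nu$ occurs in it, so by induction $J\setminus\{\nu,\sigma\}$ does too. Hence $J\setminus\sigma$ occurs in $Y$.
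\end{proof}

\end{document}
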